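\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\KG}{\mathrm{KG}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\begin{document}

\title{A Brauer--Fowler theorem for odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, without the classification of the finite simple groups, that the order of a finite group of $p$-rank at least $2$ is bounded in terms of the orders of the centralizers of its elements of order $p$.
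\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Brauer and Fowler \cite{BF}, only finitely many finite simple groups contain an involution with a given centralizer. This is why one can expect to recognize a simple group from its $2$-local structure. The proof rests on the fact that two involutions generate a dihedral group, and so it says nothing about odd primes.

Simple groups nevertheless have to be recognized from odd local data, notably in the programme of Meierfrankenfeld, Stellmacher and Stroth \cite{MSS}. A typical result is the theorem of Parker and Stroth \cite{PS1} which identifies $\mathrm M(23)$ and $\mathrm F_2$ from the centralizer of an element of order $3$. There, control of the whole group is gained by constructing involution centralizers, with arguments special to the configuration. Behind such theorems lies a general question: does the $p$-local structure of a group confine it to finitely many possibilities?

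For $p=3$, Higman \cite{Higman} showed that it does for simple groups with more than one class of elements of order $3$ (see the introduction of \cite{Astill}). He used the fact that the $(3,3,3)$ triangle group is virtually abelian, which has no counterpart for $p\ge5$. For these primes, as far as we know, the only general answer comes from Hartley's theorem \cite{Hartley}. That theorem depends on the classification of the finite simple groups, and so cannot contribute to a proof of it. Further variants of the Brauer--Fowler theorem can be found in \cite{DES,GR}. This article gives an answer, for every prime, which is independent of the classification.

\begin{definition}
Suppose that $G$ is a finite group and $p$ is a prime. Then $m_p(G)$ is the largest rank of an elementary abelian $p$-subgroup of $G$, and $c_p(G)$ is the largest order of the centralizer in $G$ of an element of order $p$.
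\end{definition}

We prove the following two theorems.

\begin{theorem}\label{Main1}
There is a function $f$ such that, if $G$ is a finite group and $p$ is a prime with $m_p(G)\ge 2$, then $|G|\le f(c_p(G))$.
\end{theorem}

\begin{theorem}\label{Main2}
There is a function $f_1$ with the following property. If $G$ is a finite group, $p$ is a prime and $|N_G(Q)|\le n$ for every $p$-subgroup $Q$ with $m_p(N_G(Q)/Q)\le 1$, then $|G|\le f_1(n)$.
\end{theorem}

For example, if a Sylow $p$-subgroup $S$ is elementary abelian, then $|G|$ is bounded in terms of the normalizers of $S$ and of its maximal subgroups.

A group has \emph{local characteristic $p$} if $C_L(O_p(L))\le O_p(L)$ for each of its $p$-local subgroups $L$. A proper subgroup $H$ of $G$ is \emph{strongly $p$-embedded} if $p$ divides $|H|$ but does not divide $|H\cap H^g|$ for any $g\in G\setminus H$.

\begin{corollary}\label{Cor}
The following hold.
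\begin{enumerate}
\item A finite $p$-group of rank at least $2$ is a Sylow $p$-subgroup of only finitely many finite groups of local characteristic $p$.
\item A finite group of $p$-rank at least $2$ is strongly $p$-embedded in only finitely many finite groups.
\end{enumerate}
\end{corollary}

Strongly $p$-embedded subgroups obstruct the passage from local to global information, and their treatment in \cite{PS2} assumes that the simple sections of $2$-local subgroups are known. No assumption of this kind is made here.

We mention the limits of these results. The function $f$ is not explicit. Frobenius groups with complement of order $p$ show that Theorem~\ref{Main1} fails when $m_p(G)=1$, and we prove nothing about simple groups with cyclic Sylow $p$-subgroups. Also, unlike Hartley, we require a bound on the centralizer of every element of order $p$.

The proof counts the $G$-covers of the affine line in characteristic $p$ with a prescribed local behaviour, or \emph{type}, at infinity. Types and their slopes are introduced in Section~2. In Section~3 we study covers over a valued field. Such a cover is made up of pieces governed by $p$-local subgroups and of further covers of the affine line, its \emph{tails}. The slopes of the tails satisfy an inequality, and we find a necessary condition for equality. The main result of Section~4 is that, up to a factor depending only on $c_p(G)$ and the slopes, there are no more covers than choices of tails. In Section~5 we count covers with a transcendental parameter twice, first making the parameter small and then making it large. An elementary abelian subgroup of order $p^2$ lets us make the slope inequality strict. In Section~6 this yields an inequality of the shape $N^q\le CN^{q-\eta}$ with $\eta>0$. So the numbers of covers are bounded, and a bound for $|G|$ follows.

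Several of the tools have a history. Tails and the counting of their slopes come from Raynaud \cite{Ray1,Ray2}. For patching see Harbater \cite{Harbater}. Deforming a wild cover until it degenerates is an idea used by Pries \cite{Pries}, and is analogous to Mori's bend and break \cite{Mori}. The function $R$ of Section~3 is essentially the largest ramification break of Abbes and Saito \cite{AS}. Convexity results closely related to ours appear in \cite{Bah,CTT,Kedlaya,Ramero}; we give direct proofs because we need the case of equality.

Throughout, $G$ is a finite group, all fields have characteristic $p$, and $k$ and $\KK$ are algebraically closed fields. We write $\wp$ for the Artin--Schreier map $u\mapsto u^p-u$, and also for the map $1\otimes\wp$ on $V\otimes_{\mathbb F_p}L$, where $V$ is an elementary abelian $p$-group and $L$ is a field. Our notation for ramification follows \cite{Serre}.

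\section{Preliminary facts about covers and their types}

Let $U$ be $\A^1$ or $\Gm$ over $k$, with coordinate $t$. The points of $\PP^1\setminus U$ are the \emph{punctures}. A \emph{$G$-cover} of $U$ is a finite \'etale $G$-torsor over $U$, not necessarily connected. Covers are counted up to isomorphism, so they correspond to conjugacy classes of homomorphisms $\pi_1(U)\to G$. The image is the \emph{monodromy group}. Let $\Gamma$ be the absolute Galois group of $K=k((1/t))$, with upper ramification groups $\Gamma^u$.

\begin{definition}
A \emph{type} over $k$ is a continuous homomorphism $\phi:\Gamma\to G$, taken up to conjugacy. It is \emph{wild} if $p$ divides $|\phi(\Gamma)|$. The \emph{slope} of a wild type is the largest $\sigma$ with $\phi(\Gamma^\sigma)\ne1$, and we set $V(\phi)=\phi(\Gamma^\sigma)$. Other types have slope $0$. A type of slope greater than $1$ is \emph{pure} if $\phi(\Gamma^u)\le V(\phi)$ for all $u>1$.
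\end{definition}

A cover has a type at $\infty$ and, using $1/t$ in place of $t$, a type at $0$.

Suppose that $\phi$ is wild of slope $\sigma$, with image $I$ of order $e$. Then $P=O_p(I)$ is a Sylow $p$-subgroup of $I$, $I/P$ is cyclic, and $V(\phi)$ is an elementary abelian subgroup of $Z(P)$ which is normal in $I$. Let $L/K$ be the extension cut out by $\phi$, let $d$ be the exponent of its different and let $z$ be a uniformizer. Put $i(g)=\ord(gz-z)$ for $1\neq g\in I$. By \cite[Chapters III and IV]{Serre},
\begin{equation}\label{slope}
\ord(dt/dz)=d-2e\quad\text{and}\quad e(\sigma+1)=d+\max_{g\ne1}i(g).
\end{equation}
The maximum is at least $2$ and is attained exactly on $V(\phi)\setminus\{1\}$.

If $q$ is a power of $p$, $\lambda\ne0$ and $t=w^q-\lambda w$, then $k((1/w))/K$ is Galois with a single break, at $1$. So the absolute Galois group $\Gamma'$ of $k((1/w))$ satisfies
\begin{equation}\label{herbrand}
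\Gamma^u=(\Gamma')^{1+q(u-1)}\quad\text{for }u>1.
\end{equation}

By the theorem of Katz and Gabber \cite{Katz}, every type $\phi$ is the type at $\infty$ of a cover $\KG(\phi)$ of $\Gm$ which is tame at $0$ and has monodromy group $\phi(\Gamma)$. In particular, each of its components has just one point over $\infty$.

\begin{lemma}\label{finite}
Prescribe a type of slope at most $s$ at each puncture of $U$. The number of $G$-covers of $U$ with these types is bounded in terms of $|G|$ and $s$. It does not change when $k$ is replaced by a larger algebraically closed field.
\end{lemma}

\begin{proof}
Let $Z$ be the smooth projective model of a component of the fibre product of the Katz--Gabber covers of the prescribed types. Its degree over $\PP^1$ is at most $|G|^2$, and its genus $g$ is bounded by \eqref{slope} and the Riemann--Hurwitz formula. A cover with the prescribed types becomes \'etale over $Z$. It is therefore given by a homomorphism to $G$ from a fixed extension of $\Gal(Z/\PP^1)$ by $\pi_1(Z)$. The group $\pi_1(Z)$ is generated by $2g$ elements and is unchanged by extension of $k$ \cite[Expos\'e X]{SGA}. Finally, extension of $k$ induces surjections on the local Galois groups, so distinct types remain distinct.
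\end{proof}

We write $N(\phi)$ for the number of $G$-covers of $\A^1$ with type $\phi$ at $\infty$. We write $N(\sigma)$ for the maximum of $N(\phi)$ over all $k$ and all types of slope $\sigma$ over $k$, with $N(\sigma)=0$ if there are none. This is finite by Lemma~\ref{finite}.

\begin{lemma}\label{one}
A non-trivial cover of $\A^1$ has slope at least $1$ at $\infty$. If the slope is $1$, then its monodromy group is the image of its type.
\end{lemma}

\begin{proof}
The type is wild, as $\A^1$ has no non-trivial tame covers. A component of degree $n$ and genus $g$ satisfies $2g-2=n(\sigma-1)-(n/e)\max i$, by \eqref{slope}. If $\sigma\le 1$, this forces $\sigma=1$ and $n=e$.
\end{proof}

Let $m$ be the $p'$-part of $|G|$ and let $x^m=t$. A polynomial in $x$ is \emph{reduced} if all its exponents are prime to $p$. Let $\phi$, $I$ and $P$ be as above and put $V=V(\phi)$. Then $\Gamma$ acts on $V$ through $\mu_m=\Gal(K(x)/K)$. A $\mu_m$-invariant $f\in V\otimes k(x)$ defines a class in $H^1(k(t),V)$ by the equation $\wp u=f$. If $Z$ is an $I$-cover which agrees with $\KG(\phi)$ modulo $P$, then multiplying its monodromy by this cocycle gives the \emph{twist} $Z\cdot f$, which may have further branch points at the poles of $f$.

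Types are twisted in the same way. The group $H^1(\Gamma,V)$ is the group of invariant reduced polynomials $f\in V\otimes k[x]$, and the slope of $f$ is $(\deg f)/m$. If a type and $f$ have different slopes, then the twist has the larger of the two.

\begin{lemma}\label{twist}
With this notation the following hold.
\begin{enumerate}
\item There is a non-zero invariant reduced polynomial of slope at most $1$.
\item If $\phi$ is pure, then $\phi=\phi_1\cdot f$ for an invariant reduced polynomial $f$ and a homomorphism $\phi_1:\Gamma\to I$ of slope at most $2(p+1)|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v\in V\otimes k$ is an eigenvector for $\mu_m$, then $vx^j$ is invariant for some $j$ with $0<j\le m$. Taking $p$th roots until the exponent is prime to $p$ gives (i).

For (ii), let $L_1/K$ be cut out by $\phi$ modulo $V$. Its slope is at most $1$, so the exponent $d_1$ of its different is less than $2|I|$. There is an element of $L_1$ of trace $1$ with a pole of order at most $d_1$. Averaging against this element expresses any cocycle of $I/V$ of positive degree with values in $V\otimes L_1$ as a coboundary, and raises pole orders by at most $d_1$.

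Let $a$ be a normalized $2$-cocycle defining $I$ as an extension of $I/V$ by $V$. Write $a=\partial b$. As $\wp a=0$, we can also write $\wp b=\partial h$, where $h\in V\otimes L_1$ has a pole of order at most $(p+1)d_1$. Choose $u$ with $\wp u=h$. The cochain $\partial u-b$ on $\Gamma$ takes values in $V$ and has coboundary $-a$. So it defines a lift $\phi_1:\Gamma\to I$ of $\phi$ modulo $V$ which is trivial over $L_1(u)$. The slope of $\phi_1$ is at most $\max(1,(p+1)d_1)$, and any two lifts differ by a twist.
\end{proof}

Now let $\KK\supseteq k$ and let $\OO\supseteq k$ be a valuation ring of $\KK$, possibly $\KK$ itself. By Artin--Schreier theory, for both $\OO[x]$ and $\OO((1/x))$ the group $H^1(-,\mathbb F_p)$ consists of the reduced polynomials over $\OO$, and $H^2(-,\mathbb F_p)=0$. So these two rings have the same pro-$p$ fundamental group $\Pi(\OO)$, this group is free, and the maps $\Pi(\KK)\to\Pi(\OO)\to\Pi(k)$ are surjective.

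A type over $\KK$, restricted to $\KK((1/x))$, gives a homomorphism from $\Pi(\KK)$ to a $p$-group. We call the type, or the homomorphism, \emph{integral at $\OO$} if it factors through $\Pi(\OO)$, and \emph{constant} if it factors through $\Pi(k)$. Integrality is equivalent to the corresponding cover of the affine $x$-line being unramified at the Gauss valuation. Indeed, the latter condition defines a quotient of $\Pi(\KK)$ which maps onto the free group $\Pi(\OO)$ and has the same $H^1$.

For $\alpha\in\KK$, let $\tau_\alpha$ be the automorphism of $\KK((1/x))$ with $x\mapsto x(1+\alpha/t)^{1/m}$. It sends $t$ to $t+\alpha$.

\begin{lemma}\label{translate}
Suppose that $\psi$ is a type over $k$, $\KK=\ov{k(\alpha)}$, and $\OO\supseteq k$ is a valuation ring of $\KK$ with $\alpha\notin\OO$. If $\tau_\alpha^*\psi$ is integral at $\OO$, then $\psi$ has slope at most $1$.
\end{lemma}

\begin{proof}
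The valuation rings of $\KK/k$ which do not contain $\alpha$ are conjugate over $k(\alpha)$, so $\tau_\alpha^*\psi$ is integral at all of them. If $\alpha\in\OO'$, then $\tau_\alpha$ preserves $\OO'((1/x))$. Thus $\tau_\alpha^*\psi$ is integral at every valuation ring of $\KK/k$.

A homomorphism $\theta$ from $\Pi(\KK)$ to a $p$-group with this property is constant. For, by induction, it is constant modulo a central subgroup of order $p$. As $\Pi(k)$ is free, $\theta$ is then the product of a constant homomorphism and a character. This character is everywhere integral, so its reduced polynomial has coefficients in $k$.

For $\beta\in k$, apply an automorphism of $\KK/k$ sending $\alpha$ to $\alpha+\beta$. This shows that $\tau_{\alpha+\beta}^*\psi\cong\tau_\alpha^*\psi$ over $\KK((1/x))$. Hence $\tau_\beta$ lifts to the extension $L$ of $\KK((1/x))$ cut out by $\psi$. Put $e=[L:\KK((1/t))]$. For every power $q$ of $p$, it follows that $L$ is Galois of degree $qe$ over $\KK((1/(t^q-t)))$.

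Suppose that $\psi$ has slope $\sigma>1$. By \eqref{herbrand}, the largest break of this extension is $1+(\sigma-1)/q$. An irreducible character $\chi$ which is non-trivial on the last ramification group has Swan conductor $\chi(1)(1+(\sigma-1)/q)$, and this is an integer \cite[VI, \S2]{Serre}. Therefore $q\le\chi(1)(\sigma-1)\le\sqrt{qe}\,(\sigma-1)$, which is false for large $q$.
\end{proof}

\section{The structure of a cover over a valued field}

In this section $F$ is algebraically closed and complete for a non-trivial absolute value. We fix a copy $\wt F\subset F$ of the residue field, containing $k$ whenever a trivially valued subfield $k$ is given. Curves over $F$ are identified with their Berkovich spaces, for which we refer to \cite{ABBR,Berkovich,CTT}.

Unless we say otherwise, points are of type $2$. A point $\xi$ of the line is the boundary of a closed disc $D_\xi$ of radius $r(\xi)$, and paths are parametrized by $\log r$. The boundaries $\xi_r$ of the discs $|t|\le r$ form the \emph{axis}.

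Let $Y$ be a $G$-cover of a Zariski open subset of $\PP^1_F$, and let $y\in Y$ lie over $\xi$. The stabilizer $G_y$ is the Galois group of the extension $\HH(y)/\HH(\xi)$ of completed residue fields. Its inertia subgroup $I_y$ is a normal $p$-subgroup. We call $\xi$ and $y$ \emph{wild} if $I_y\ne1$. If $\xi$ is not wild, the residue fields over $\xi$ define a $G$-cover of an open subset of the line over $\wt F$, the \emph{reduction} of $Y$ at $\xi$. We use the following standard facts.

\smallskip
(F1) If $\xi$ is not wild, then near $\xi$ the cover $Y$ is the base change of its reduction \cite[Theorem 3.4.1]{Berkovich}. So, on a thin annulus just outside $D_\xi$, it is determined by the type at $\infty$ of the reduction. If also $Y$ is \'etale over $D_\xi$, then by purity the reduction is \'etale over $\A^1$ and $Y$ is its base change on a slightly larger disc. In this case $D_\xi$ contains no wild points.

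(F2) The type at a branch point determines the cover on a small punctured disc. Branched covers of open subsets which together cover $\PP^1$ can be glued, and by rigid GAGA the result is algebraic.

(F3) By semistable reduction, a cover $Y$ of $U$ has a \emph{skeleton}. This is a finite tree $T$ in the line, with a leg running to each puncture. The complement in $U$ of the vertices is a disjoint union of open discs, an open annulus for each edge and a punctured disc for each leg, and the preimage of each piece is a disjoint union of pieces of the same kind. The preimage $\wt T$ of $T$ is a deformation retract of $Y$, and $I_y$ is constant along each of its edges. One can choose $T$ with the number of vertices bounded in terms of $|G|$ and the genus of a component of $Y$, and one can enlarge $T$ to include any given point as a vertex.
\smallskip

The next lemma is immediate from (F1) and (F2).

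\begin{lemma}\label{patch}
Suppose that $Y$ is a $G$-cover of $U$ over $\wt F$ with type $\phi$ at $\infty$. Let $Z$ be a $G$-cover over $F$ for which $\xi_1$ is not wild, and whose reduction at $\xi_1$ has type $\phi$ at $\infty$. Then there is a $G$-cover over $F$ which agrees with $Y_F$ on $|t|\le1$ and with $Z$ on $|t|>1$. Its reduction at $\xi_1$ is $Y$. \qed
\end{lemma}

For the rest of this section, $Y$ is a $G$-cover of $U$ over $F$ with wild types at the punctures. Their slopes are $\sigma_\infty$ and, if $U=\Gm$, $\sigma_0$.

\begin{definition}
A \emph{tail} of $Y$ is a closed disc $D\subset U$ which is maximal subject to its boundary not being wild. Its \emph{slope} $\sigma(D)$ is the slope at $\infty$ of the reduction of $Y$ at the boundary. It is \emph{essential} if $\sigma(D)>1$. The cover $Y$ is \emph{admissible} if $U=\A^1$ or every point of the axis is wild.
\end{definition}

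By maximality the reduction at a tail is non-trivial, so $\sigma(D)\ge1$ by Lemma~\ref{one}.

Call $z\in\HH(y)$ a \emph{parameter} at $y$ if, after an affine change over $F$, it has absolute value $1$ and its residue is a separating element of the residue field over $\wt F$. Normalize $z$ in this way. Then $\HH(y)$ is unramified over the completion of $F(z)$. So $d/dz$ preserves the valuation ring, and Taylor's formula with Hensel's lemma gives
$$|gw-w-(gz-z)\,dw/dz|\le|gz-z|^2\quad\text{for }g\in I_y\text{ and }|w|\le1.$$
Hence, for $1\ne g\in I_y$, the element
$$\varphi_g=(gz-z)\,dt/dz$$
is non-zero and, up to a factor with residue $1$, does not depend on $z$. If $y$ is wild, define
$$R(\xi)=\min_{1\ne g\in I_y}|\varphi_g|\quad\text{and}\quad V_y=\{g\in I_y\mid |\varphi_g|\le R(\xi)\}.$$
Note that $V_{gy}=gV_yg^{-1}$ for $g\in G$. If $\xi$ is not wild, put $R(\xi)=r(\xi)$. Finally, set $h=-\log R$ and $\delta=\log(r/R)$.

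\begin{lemma}\label{radius}
The following hold.
\begin{enumerate}
\item The function $h$ is continuous and piecewise linear along paths. We have $\delta\ge0$, and $\delta(\xi)>0$ if and only if $\xi$ is wild.
\item At a wild point $\xi$, the sum of the outgoing derivatives of $h$ is non-negative. If it is zero, then $V_{y'}=V_y$ for $y'$ close to $y$ in each direction at $y$.
\item The derivative of $h$ is $\sigma(D)-1$ on leaving a tail $D$, is $\sigma_\infty-1$ on approaching $\infty$ and, if $U=\Gm$, is $\sigma_0+1$ on approaching $0$.
\item Let $E$ be a component of $U\setminus T$ attached to a wild point $\xi$. Then $R$ is constant on the wild points of $E$. For $a\in E(F)$, the cover is trivial over the open disc of radius $R(\xi)$ about $a$, and has monodromy group $V_y$ over the closed disc. In particular, $V_y$ is a non-trivial $p$-group.
\end{enumerate}
\end{lemma}

\begin{proof}
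The directions $v$ at $y$ are the points of the residue curve. Given $v$, choose a function $z$ whose residue is a uniformizer at $v$. It is a parameter at $y$ and at the points $y'$ near $y$ in the direction $v$. The group $I_{y'}$ consists of those $g$ which fix $v$ and have $|gz/z-1|<1$ at $y'$, and it contains $I_y$. For $1\neq g\in I_{y'}$, the derivative of $-\log|\varphi_g|$ in the direction $v$ is $\ord_v\wt\varphi_g$, where $\wt\varphi_g$ is the residue of a scalar multiple of $\varphi_g$ of absolute value $1$.

At $y$ we have $|dt/dz|\le r(\xi)$, with equality if $y$ is not wild. For $g\in I_{y'}$, we have $|gz-z|<1$ at $y$ if $g\in I_y$, and $|gz-z|=1$ otherwise. This gives continuity and the assertions about $\delta$. On an edge of $\wt T$ we may take $z$ to be a coordinate on the annulus. Then $\varphi_g$ has no zeros there, so $h$ is a maximum of finitely many linear functions. This proves (i).

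Let $y$ be wild. The derivative of $h$ in the direction $v$ is the maximum of $\ord_v\wt\varphi_g$ over $1\ne g\in V_y$, and the non-trivial elements of $V_{y'}$ are those which attain it. Since $\sum_v\ord_v\wt\varphi_g=0$ for each $g$, the sum of these maxima is non-negative, and it is zero only if all the $\wt\varphi_g$ have the same divisor. The map to the line multiplies lengths by the local degree, and the local degrees over any one direction at $\xi$ add up to $|G_y|$. So the sum at $y$ is $|G_y|$ times the sum at $\xi$, and (ii) holds.

At a tail, with $v$ over $\infty$, we have $\ord_v\wt\varphi_g=i(g)+d-2e$, calculated in the reduction. By \eqref{slope} the maximum is $e(\sigma(D)-1)$, and the local degree is $e$. The same calculation applies near $\infty$, with $z$ a uniformizer at an $F$-point over $\infty$. Near $0$ it applies with $\ord(dt/dz)=d$. This is (iii).

For (iv), identify a component over $E$ attached to $y$ with the disc $|z|<1$. Its stabilizer acts freely on the $F$-points. So $dt/dz$ and, for $g\ne1$ in the stabilizer, $gz-z$ have no zeros and hence have constant absolute values. It follows that the stabilizer is $I_y$ and that each $|\varphi_g|$ is constant on the disc. Put $\varepsilon=\min_{g\ne1}|gz-z|$, so that $R(\xi)=\varepsilon|dt/dz|$. A point of the disc is wild exactly when its radius exceeds $\varepsilon$, and then its inertia group contains $V_y$. If $t(z_0)=a$, the zeros of $t-a$ are the points $gz_0$. Hence $t$ maps $|z-z_0|<\varepsilon$ isomorphically onto $|t-a|<R(\xi)$, and $|z-z_0|\le\varepsilon$ is a component over the closed disc with stabilizer $V_y$.
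\end{proof}

Suppose that $Y$ is admissible. Then every point which is not wild lies in a tail. Deleting the parts of $T$ inside tails, we may and do assume that all edges of $T$ consist of wild points, that each leg begins at a wild vertex, and that each vertex which is not wild is the boundary of a tail. By Lemma~\ref{radius} (iii) and (iv), the boundary of every essential tail is a vertex.

\begin{lemma}\label{budget}
Suppose that $Y$ is admissible. Then
$$\sum_D(\sigma(D)-1)\le\begin{cases}\sigma_\infty-1&\text{if }U=\A^1,\\ \sigma_\infty+\sigma_0&\text{if }U=\Gm,\end{cases}$$
where $D$ runs through the tails. If equality holds, then $V_y$ is constant on each connected component of the wild part of $\wt T$.
\end{lemma}

\begin{proof}
Subdivide $T$ so that $h$ is linear on each edge. Then $V_y$ is constant on each edge of $\wt T$. Add the inequalities of Lemma~\ref{radius} (ii) over the wild vertices. Directions off $T$ contribute nothing, by (iv), and the two contributions of an edge joining wild vertices cancel. The remaining terms are given by (iii). If equality holds, then it holds at every wild vertex.
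\end{proof}

By Lemma~\ref{radius} (iii), for large $r$ we have $\delta(\xi_r)=\delta_\infty(r)$, where $\delta_\infty(r)=\sigma_\infty\log r+\gamma$. The constant $\gamma$ depends only on the type at $\infty$, and we call it the \emph{offset} of that type. If $U=\Gm$, then for small $r$ we similarly have $\delta(\xi_r)=\delta_0(r)$, where $\delta_0(r)=-\sigma_0\log r+\gamma'$.

\begin{lemma}\label{convex}
The following hold.
\begin{enumerate}
\item On any interval of wild points of the axis, $\delta$ is a convex function of $\log r$.
\item For all $r$ we have $\delta(\xi_r)\ge\delta_\infty(r)$ and, if $U=\Gm$, $\delta(\xi_r)\ge\delta_0(r)$.
\item If the type $\phi$ at $\infty$ is defined over $\wt F$, then its offset is $0$ and $|V_y|=|V(\phi)|$ over $\xi_r$ for large $r$.
\item Twisting by a polynomial of smaller slope does not change the offset.
\end{enumerate}
\end{lemma}

\begin{proof}
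Consider a branch of $T$ which leaves the axis at a wild point. It contains no puncture, so its wild part ends in tails. Adding the inequalities of Lemma~\ref{radius} (ii) over this part shows that the derivative of $h$ into the branch is at most $-\sum(\sigma(D)-1)\le0$. So the two derivatives along the axis have non-negative sum, and (i) follows.

By (i), $\delta\ge\delta_\infty$ on the maximal wild interval reaching $\infty$. If this interval has a lower end, then $\delta_\infty\le\delta=0$ there, and $\delta_\infty$ is negative beyond it. The argument at $0$ is the same, so (ii) holds.

In (iii) we may choose $z$ so that each $\varphi_g$ is a Laurent series in $z$ over $\wt F$, and the assertion follows from \eqref{slope}. For (iv), let $\sigma'<\sigma_\infty$ be the slope of the polynomial. For large $|a|$, the twist is trivial on a disc about $a$ whose radius is a constant multiple of $|a|^{1-\sigma'}$. This exceeds $R(\xi_{|a|})$, so Lemma~\ref{radius} (iv) shows that $R(\xi_{|a|})$ is unchanged.
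\end{proof}

\section{The number of covers with given types}

Until the proof of Theorem~\ref{Main1} is complete, we assume that $m_p(G)\ge2$ and $c_p(G)\le c$. A quantity is \emph{bounded} if it is bounded in terms of $c$ and of an upper bound $s$ for the slopes under discussion. The letter $C$ denotes a bounded constant.

A Sylow $p$-subgroup of $G$ has order at most $c$, so every $p$-local subgroup has order at most $n_0=c\cdot c!$. Consequently a group $J$ with $O_p(J)\ne1$ has a bounded number of embeddings in $G$ up to conjugacy. By \eqref{slope}, the slopes of all types lie in $\frac1M\mathbb Z$, where $M=n_0!$.

The first lemma of this section will allow us to replace $G$ by a group of bounded order. For a finite group $J\ge I$, say that $J$ \emph{realizes} $\phi:\Gamma\to I$ if some $J$-cover of $\A^1$ has type $\phi$ at $\infty$.

\begin{lemma}\label{uniform}
Given a finite group $I$ and a number $s$, there is an integer $n$ with the following property. If a surjection $\phi:\Gamma\to I$ of slope at most $s$, over any $k$, is realized by some finite group, then it is realized by a group of order at most $n$.
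\end{lemma}

\begin{proof}
The curves $\KG(\phi)$ have degree $|I|$ over $\PP^1$, and their genus is bounded in terms of $|I|$ and $s$. So each is given by an algebra structure and an $I$-action on one of finitely many vector bundles on $\PP^1$. Hence there are a scheme $B$ of finite type over $\ov{\mathbb F}_p$ and an $I$-torsor $\mathcal Z$ over $\Gm\times B$ which has all of them among its geometric fibres.

Say that $J$ realizes a point $b\in B$ if it realizes the type at $\infty$ of a geometric fibre over $b$. By Lemma~\ref{finite} the choice of geometric fibre is immaterial. We show by Noetherian induction that, for every closed $B'\subseteq B$, finitely many groups suffice to realize all the realizable points of $B'$. We may suppose that $B'$ is irreducible, with generic point $\eta$, and that some $b\in B'$ is realized by a group $J$.

We claim that $J$ realizes $\eta$. If $b\ne\eta$, choose a discrete valuation ring dominating the local ring of $B'$ at $b$, and let $F$ be the completed algebraic closure of its field of fractions. For $\mathcal Z_F$ the point $\xi_1$ is not wild, and the reduction there is a geometric fibre over $b$. Apply Lemma~\ref{patch} to the $J$-cover induced from $\mathcal Z_F$ and a $J$-cover realizing $b$. The result is a $J$-cover of $\A^1_F$ which realizes $\eta$, as claimed.

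A $J$-cover realizing $\eta$ is isomorphic to the cover induced from $\mathcal Z$ on a punctured \'etale neighbourhood of $\infty$. These data are defined over a finitely generated ring, so $J$ realizes every point of a dense open subset of $B'$. Induction applies to the complement.
\end{proof}

\begin{proposition}\label{count}
Prescribe wild types over $F$, of slope at most $s$, at the punctures of $U$. Let $\mathcal Y$ be the set of admissible $G$-covers with these types, and suppose that it is not empty. Then
$$|\mathcal Y|\le C\max_{Y\in\mathcal Y}\prod_D N(\sigma(D)),$$
where $D$ runs through the essential tails of $Y$.
\end{proposition}

\begin{proof}
By Lemma~\ref{budget} all tails have slope at most $2s+1$. Choose $n\ge n_0$ satisfying Lemma~\ref{uniform} for this slope and for all $I$ of order at most $n_0$. Put $\Omega=\Sym(n!)$, a group of bounded order. Every group of order at most $n$ has a semiregular embedding in $\Omega$, and this is unique up to conjugacy.

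Let $T$ be a skeleton of an admissible cover, and call a vertex essential if it is the boundary of an essential tail. For an essential vertex $v$, let $X_v$ be an open disc slightly larger than the tail, as in (F1). For any other vertex $v$, let $X_v$ be the component containing $v$ of the complement in $U$ of the remaining vertices. The sets $X_v$ cover $U$, and they meet in one annulus for each edge.

If $v$ is not essential, then $X_v$ is disjoint from the essential tails. Each component over $X_v$ is then contractible and contains a single point $y$ over $v$, so its stabilizer is $G_y$. Moreover $O_p(G_y)\ne1$. This is clear if $v$ is wild, and otherwise it follows from Lemma~\ref{one}.

\smallskip
\emph{Step 1. For each $Y\in\mathcal Y$ there is an $\Omega$-cover $Y^*$ of $U$ with the following properties.}
\begin{enumerate}
\item[(a)] Its types at the punctures are the prescribed types, with their images embedded semiregularly in $\Omega$.
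\item[(b)] It has the same essential tails as $Y$, and at each of them the types of the two reductions cut out the same field.
\item[(c)] At every point, of any type, outside the essential tails, $Y$ and $Y^*$ define the same extension of the completed residue field.
\end{enumerate}

Take a skeleton of $Y$. If $v$ is not essential, then $|G_y|\le n_0$. We take a component of $Y$ over $X_v$ and induce it to $\Omega$ along a semiregular embedding of $G_y$. If $v$ is essential, the type of the reduction at $v$ is realized by $G$, and hence by a group $J$ of order at most $n$. We take the base change to $X_v$ of such a $J$-cover and induce it semiregularly to $\Omega$. On the annulus belonging to an edge, both adjacent pieces are induced semiregularly from a component of $Y$, and so they are isomorphic. Gluing by (F2) gives $Y^*$. Properties (a) and (c) hold by construction. The two covers have the same wild points, so (b) holds as well.

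\smallskip
By (a) and Lemma~\ref{finite}, the number of possibilities for $Y^*$ is bounded. It therefore suffices to prove the following.

\smallskip
\emph{Step 2. For a given $Z$, the number of $Y\in\mathcal Y$ with $Y^*\cong Z$ is at most $C\prod_DN(\sigma(D))$, where $D$ runs through the essential tails of $Z$.}

Take a skeleton of $Z$ with a bounded number of vertices, and form the sets $X_v$. As $\mathcal Y$ is finite, the discs at the essential vertices can be chosen small enough to serve for all the relevant $Y$.

Suppose that $v$ is not essential, and let $\mathcal X$ be a component of $Z$ over $X_v$. By (c), the pullback of $Y$ to $\mathcal X$ is a topological covering. It is trivial because $\mathcal X$ is contractible. So $Y|_{X_v}$ is induced from $\mathcal X$ by a homomorphism $\Gal(\mathcal X/X_v)\to G$, which is injective by (c). As $\Gal(\mathcal X/X_v)$ has a non-trivial normal $p$-subgroup, there is a bounded number of possibilities for $Y|_{X_v}$.

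Suppose that $v$ is the boundary of the essential tail $D$. Then $Y|_{X_v}$ is determined by its reduction. By (b), the type of the reduction is given by an embedding in $G$ of a fixed group with a non-trivial normal $p$-subgroup. So there are at most $CN(\sigma(D))$ possibilities for $Y|_{X_v}$.

Finally, each annulus $X_v\cap X_w$ contains wild points. The monodromy group of $Y$ over it therefore contains an element of order $p$, and its centralizer has order at most $c$. So there are at most $c$ ways to glue along each edge. This proves Step~2.
\end{proof}

\section{Three constructions of covers}

We now derive inequalities between the numbers $N(\phi)$. By Lemma~\ref{finite}, the number of covers with given types over $\KK$ may be calculated over the completion of $\KK$ for any absolute value. We use this repeatedly.

\begin{lemma}\label{pullback}
Suppose that $\phi$ is pure of slope $\sigma$ and that $q$ is a power of $p$. Then there is a pure type $\phi'$ of slope $1+q(\sigma-1)$ with $N(\phi')\ge N(\phi)^q$.
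\end{lemma}

\begin{proof}
Choose $F$ with residue field $k$, and $\lambda\in F$ with $|\lambda|>1$. Let $\phi'$ be the pullback of $\phi$ along the \'etale map $t=w^q-\lambda w$. By \eqref{herbrand} it is pure of the stated slope.

We may assume that there is a cover $Y$ of $\A^1_k$ of type $\phi$. The preimage of $|t|\le1$ in the $w$-line consists of $q$ disjoint discs, each having a neighbourhood which maps isomorphically onto its image. Pull back $Y_F$. By Lemma~\ref{patch}, over each of the $q$ discs we may replace the pullback by any cover of type $\phi$. The choices can be recovered as reductions, so we obtain $N(\phi)^q$ different covers of type $\phi'$.
\end{proof}

The second construction deals with types which are not pure. It needs the following lemma.

\begin{lemma}\label{pgroup}
Suppose that $Y$ is a connected Galois cover of $\A^1_F$ with group $J$. Assume that
\begin{enumerate}
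\item[(a)] $\xi_1$ is not wild, and each component of the reduction at $\xi_1$ has just one point over $\infty$; and
\item[(b)] the type at $\infty$ of every non-trivial Galois quotient of $Y$ has offset $0$.
\end{enumerate}
Then $J$ is a $p$-group.
\end{lemma}

\begin{proof}
Assume that $J\ne1$ and let $\sigma$ be the slope at $\infty$. By Lemma~\ref{convex} (ii), $\delta(\xi_r)\ge\sigma\log r$. Thus $\xi_r$ is wild for $r>1$, and the unit disc is a tail. Equality holds for $r=1$ and for large $r$, so by convexity it holds for all $r\ge1$. Hence the unit disc has slope $\sigma$. So we have equality in Lemma~\ref{budget}, and all other tails have slope $1$.

By (a) and Lemma~\ref{one}, the vertices of $\wt T$ which are not wild have valency $1$. The wild part of $\wt T$ is therefore connected, and $V_y$ is constant on it. So $V_y$ is a non-trivial normal $p$-subgroup of $J$. The hypotheses pass to $Y/V_y$, and the result follows by induction.
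\end{proof}

\begin{proposition}\label{impure}
Suppose that $\phi$ has slope $\sigma$, with $1<\sigma\le s$, and is not pure. Then $N(\phi)\le C\prod_iN(\sigma_i)$ for some slopes $\sigma_i$ with $1<\sigma_i<\sigma$ and $\sum_i(\sigma_i-1)\le\sigma-1$.
\end{proposition}

\begin{proof}
We may assume that $N(\phi)>0$. Let $V=V(\phi)$ and let $f$ be as in Lemma~\ref{twist} (i). Put $\KK=\ov{k(\mu)}$, with $\mu$ transcendental, and $\theta=\phi\cdot\mu f$. This is a type over $\KK$ with the same slope and image as $\phi$.

First take an absolute value on $\KK$, trivial on $k$, with $|\mu|<1$. The reduction of $\KG(\phi)\cdot\mu f$ at $\xi_1$ is $\KG(\phi)$, so Lemma~\ref{patch} gives $N(\theta)\ge N(\phi)$.

Now take one with $|\mu|>1$, and let $F$ be the completion. By Proposition~\ref{count} and Lemma~\ref{budget}, it is enough to show that no cover $Y$ of $\A^1_F$ of type $\theta$ has a tail of slope $\sigma$. Suppose that $D$ is such a tail. Choose a centre $\alpha\in\KK$ for $D$, taking $\alpha=0$ if $0\in D$.

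On the path from $D$ to $\infty$, the function $\delta$ is convex and has derivative $\sigma$ at both ends, so it is linear. The offset of $\theta$ is $0$ by Lemma~\ref{convex} (iii) and (iv). Hence $\delta=\sigma\log r$ on this path, and $D$ has radius $1$. In particular, $\alpha=0$ or $|\alpha|>1$.

Use Lemma~\ref{patch} to replace $Y$ over $D$ by the Katz--Gabber cover of the type of its reduction, with the tame branch point at $\alpha$. Then pull back along $t-\alpha=x^m$. This removes the tame ramification and gives a cover of the affine $x$-line. Let $Y'$ be one of its components. Then $Y'$ satisfies Lemma~\ref{pgroup} (a), and its type at $\infty$ is the restriction of $\tau_\alpha^*\theta$ to $F((1/x))$.

Consider a non-trivial quotient of the restriction of $\theta$. If $V$ has trivial image, the quotient is defined over $k$. Otherwise it is the twist of a type over $k$ by a polynomial of smaller slope. In both cases its offset is $0$. The map $\tau_\alpha$ is an isometry of each large circle $|x|=r$, so by Lemma~\ref{radius} (iv) it preserves offsets. Thus $Y'$ also satisfies Lemma~\ref{pgroup} (b), and its group is a $p$-group. As $Y'$ is unramified at the Gauss valuation, $\tau_\alpha^*\theta$ is integral.

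If $\alpha=0$, then $\theta$ and $\phi$ are both integral. So $\mu f$ is integral, contrary to $|\mu|>1$. Hence $|\alpha|>1$, and $\KK=\ov{k(\alpha)}$. Since $\theta$ and $\phi$ agree modulo $V$, Lemma~\ref{translate} shows that $\phi$ modulo $V$ has slope at most $1$. This says that $\phi$ is pure, a contradiction.
\end{proof}

Set $s_0=2(p+1)n_0+p$. The third construction is the only place where we need $m_p(G)\ge2$.

\begin{proposition}\label{pure}
Suppose that $\phi$ is pure of slope $\sigma$, with $s_0<\sigma\le s$. Then $N(\phi)\le C\prod_iN(\sigma_i)$ for some slopes $\sigma_i>1$ with
$$\sum_i(\sigma_i-1)\le\sigma-1-1/M.$$
\end{proposition}

\begin{proof}
We may assume that $N(\phi)>0$. Let $V=V(\phi)$ and write $\phi=\phi_1\cdot f$ as in Lemma~\ref{twist} (ii). Then $f$ has slope $\sigma$, and $\phi_1$ has slope less than $\sigma-p$.

We begin by splitting off a second puncture. Choose a complete algebraically closed field $k'$ with residue field $k$, and $\epsilon\in k'$ with $0<|\epsilon|<1$. Put
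$$Z=\KG(\phi_1)\cdot\frac{f}{(1-\epsilon t)^p}.$$
The reduction of $Z$ at $\xi_1$ has type $\phi$ at $\infty$. Outside the unit disc, $Z$ is branched at most at $1/\epsilon$ and $\infty$. At $\infty$, the twisting function has leading exponent $m\sigma-mp$ in $x$, which is prime to $p$. So the type $\psi$ of $Z$ at $\infty$ has slope $\sigma-p$. At $1/\epsilon$, the type takes values in $V$ and is defined by a function with a pole of order at most $p$. Modulo the image of $\wp$ this order is at most $p-1$.

Apply Lemma~\ref{patch}, forget the absolute value of $k'$ and translate $1/\epsilon$ to $0$. We obtain $N(\phi)$ different $G$-covers of $\Gm$ over $k'$. They have a common type at $\infty$, of slope $\sigma-p$, which we still call $\psi$. Their common type at $0$ is given by $\wp u=f_0$, where $f_0\in V\otimes k'[1/t]$ has degree at most $p-1$.

There is an elementary abelian $p$-subgroup $A\ge V$ of rank at least $2$. For if $|V|=p$ and $S\ge V$ is a Sylow $p$-subgroup, then either $V\ne\Omega_1(Z(S))$ and we take $A=V\Omega_1(Z(S))$, or $V$ is central in $S$ and we adjoin another subgroup of order $p$. Let $e_1,\dots,e_l$ be a basis of $A$. Put $\KK=\ov{k'(\mu_1,\dots,\mu_l)}$, with the $\mu_j$ algebraically independent. Let $\theta$ be the type at $0$ of the $A$-cover
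$$\wp u=f_0+\Big(\sum_je_j\otimes\mu_j\Big)t^{1-p}.$$
It has slope $p-1$. Let $\mathcal Y$ be the set of $G$-covers of $\Gm$ over $\KK$ with type $\theta$ at $0$ and type $\psi$ at $\infty$. Taking all $|\mu_j|<1$ and applying Lemma~\ref{patch} in the coordinate $1/t$, we get $|\mathcal Y|\ge N(\phi)$.

Now fix $E>1$ and consider two weighted Gauss absolute values on $k'(\mu_1,\dots,\mu_l)$, both trivial on $k'$, extended to $\KK$. In the first, $|\mu_j|=E$ for all $j$. In the second, $|\mu_1|=E$ and $|\mu_j|<E$ for $j>1$.

In either case, for small $|a|$, consider the disc $|t-a|\le|a|^p/E$. Expand the right hand side of the equation for $\theta$ in a normalized coordinate $t'$ on this disc. The constant term lies in the image of $\wp$, the linear term has norm $1$, and the higher terms have norm less than $1$. So the reduction over this disc is $\wp u=\ov vt'$, where $\ov v$ is proportional to the residue of $\sum_je_j\otimes\mu_j/\mu_1$. Its monodromy group is the smallest subgroup of $A$ over which $\ov v$ is defined. This is $A$ for the first absolute value and $\langle e_1\rangle$ for the second. By Lemma~\ref{radius} (iv), every member of $\mathcal Y$ has
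$$\delta_0(r)=\log E-(p-1)\log r,$$
and near $0$ on the axis $|V_y|$ is $|A|$ or $p$ respectively. On the other hand, Lemma~\ref{convex} (iii) gives
$$\delta_\infty(r)=(\sigma-p)\log r,$$
and $|V_y|=|V(\psi)|$ near $\infty$ for both absolute values.

As $|A|>p$, we may choose the absolute value so that the values of $|V_y|$ near $0$ and near $\infty$ are different. Since $\max(\delta_0,\delta_\infty)>0$, Lemma~\ref{convex} (ii) shows that every $Y\in\mathcal Y$ is admissible. Equality cannot hold in Lemma~\ref{budget}, because $|V_y|$ is not constant along the axis. Hence
$$\sum_D(\sigma(D)-1)<(\sigma-p)+(p-1)=\sigma-1$$
for every $Y\in\mathcal Y$. All slopes lie in $\frac1M\mathbb Z$, and Proposition~\ref{count} completes the proof.
\end{proof}

\section{The order of $G$ and the proofs of the main theorems}

\begin{proposition}\label{bounded}
If $1<\sigma\le s$, then $N(\sigma)$ is bounded in terms of $c$ and $s$.
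\end{proposition}

\begin{proof}
Let $\kappa$ be the maximum of $1$ and the numbers $N(\phi)^{1/(\sigma-1)}$, where $\phi$ runs through the pure types of slope $\sigma\le s_0$. The maximum exists by Lemma~\ref{finite}, as only finitely many slopes occur. We claim that, for $1<\sigma\le s$,
\begin{equation}\label{kappa}
N(\sigma)\le C\kappa^{\sigma-1}.
\end{equation}
We use induction on $\sigma\in\frac1M\mathbb Z$. Let $\phi$ have slope $\sigma$. If $\phi$ is pure and $\sigma\le s_0$, then $N(\phi)\le\kappa^{\sigma-1}$. Otherwise Proposition~\ref{impure} or \ref{pure} gives $N(\phi)\le C\prod_iN(\sigma_i)$, with $1<\sigma_i<\sigma$ and $\sum_i(\sigma_i-1)\le\sigma-1$. There are at most $Ms$ factors and $\kappa\ge1$, so \eqref{kappa} follows.

It remains to bound $\kappa$ in terms of $c$. Suppose that $\kappa>1$, and choose a pure type $\phi$ of slope $\sigma\le s_0$ with $N(\phi)=\kappa^{\sigma-1}$. Let $q$ be the least power of $p$ with $q\ge Ms_0$, and put $\sigma'=1+q(\sigma-1)$. Then $\sigma'>s_0$, and $\sigma'$ is bounded in terms of $c$. Lemma~\ref{pullback} provides a pure type $\phi'$ of slope $\sigma'$ with $N(\phi')\ge\kappa^{\sigma'-1}$. By Proposition~\ref{pure} and \eqref{kappa},
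$$\kappa^{\sigma'-1}\le N(\phi')\le C\kappa^{\sigma'-1-1/M},$$
where $C$ depends only on $c$. Therefore $\kappa\le C^M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main1}]
Let $g\in G$ have order $p$ and put $\KK=\ov{k(\mu)}$, with $\mu$ transcendental. Let $Y_0$ and $Y_\infty$ be the $G$-covers induced from the $\langle g\rangle$-covers $\wp u=1/t$ and $\wp u=\mu t$. Let $\mathcal Y$ be the set of $G$-covers of $\Gm$ over $\KK$ with the type of $Y_0$ at $0$ and the type of $Y_\infty$ at $\infty$.

First take $|\mu|<1$. Both $Y_0$ and $Y_\infty$ are trivial on the annulus $1<|t|<1/|\mu|$. So there are $|G|$ ways to glue $Y_0$ over $|t|<1/|\mu|$ to $Y_\infty$ over $|t|>1$. Two gluings give isomorphic covers only if they differ by automorphisms of the two pieces, and each piece has automorphism group $C_G(g)$. Hence $|\mathcal Y|\ge|G|/c^2$.

Now take $|\mu|>1$. Lemma~\ref{convex} (iii), applied in the coordinates $1/t$ and $\mu t$, gives $\delta_0(r)=-\log r$ and $\delta_\infty(r)=\log|\mu|+\log r$. So every member of $\mathcal Y$ is admissible, by Lemma~\ref{convex} (ii). By Lemma~\ref{budget}, each has at most $2M$ essential tails, all of slope at most $3$. Propositions~\ref{count} and \ref{bounded} now bound $|\mathcal Y|$ in terms of $c$. Hence $|G|$ is bounded in terms of $c$.
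\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main2}]
We may take $f$ to be non-decreasing. The hypothesis applies to a Sylow $p$-subgroup $S$, so $|S|\le n$. We show by downward induction on $|Q|$ that $|N_G(Q)|$ is bounded in terms of $n$ for every $p$-subgroup $Q$. We may suppose that $X=N_G(Q)/Q$ has $p$-rank at least $2$. The centralizer in $X$ of a subgroup $Q_1/Q$ of order $p$ has order at most $|N_G(Q_1)|$. Thus $c_p(X)$ is bounded by induction, and Theorem~\ref{Main1} bounds $|X|$. Taking $Q=1$ gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
If $G$ has local characteristic $p$ and Sylow $p$-subgroup $S$, then every $p$-local subgroup has order at most $|S|\cdot|S|!$, and so $c_p(G)\le|S|\cdot|S|!$. If $H$ is strongly $p$-embedded in $G$, then the centralizer of each element of order $p$ lies in a conjugate of $H$, and so $c_p(G)\le|H|$. Both statements now follow from Theorem~\ref{Main1}.
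\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Abbes and T. Saito, Ramification of local fields with imperfect residue fields, \emph{Amer. J. Math.} 124 (2002), 879--920.

\bibitem{ABBR} O. Amini, M. Baker, E. Brugall\'e and J. Rabinoff, Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta, \emph{Res. Math. Sci.} 2 (2015), Art. 7.

\bibitem{Astill} S. Astill, \emph{Odd characterizations of almost simple groups}, PhD thesis, arXiv:1209.5542.

\bibitem{Bah} A. Bah, Variation of the Swan conductor of an $\mathbb F_\ell$-sheaf on a rigid disc, arXiv:2010.14843.

\bibitem{Berkovich} V. G. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, \emph{Publ. Math. IH\'ES} 78 (1993), 5--161.

\bibitem{BF} R. Brauer and K. A. Fowler, On groups of even order, \emph{Ann. of Math.} 62 (1955), 565--583.

\bibitem{CTT} A. Cohen, M. Temkin and D. Trushin, Morphisms of Berkovich curves and the different function, \emph{Adv. Math.} 303 (2016), 800--858.

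\bibitem{DES} A. Dioguardi Burgio, K. Ersoy and E. Salati, Brauer--Fowler bounds for elements of odd prime order, arXiv:2608.15194.

\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{GR} R. M. Guralnick and G. R. Robinson, Variants of some of the Brauer--Fowler theorems, \emph{J. Algebra} 558 (2020), 453--484.

\bibitem{Harbater} D. Harbater, Patching and Galois theory, in \emph{Galois groups and fundamental groups}, MSRI Publ. 41, Cambridge Univ. Press, 2003, 313--424.

\bibitem{Hartley} B. Hartley, A general Brauer--Fowler theorem and centralizers in locally finite groups, \emph{Pacific J. Math.} 152 (1992), 101--117.

\bibitem{Higman} G. Higman, \emph{Odd characterizations of finite simple groups}, lecture notes, University of Michigan, 1968.

\bibitem{Katz} N. M. Katz, Local-to-global extensions of representations of fundamental groups, \emph{Ann. Inst. Fourier} 36 (1986), 69--106.

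\bibitem{Kedlaya} K. S. Kedlaya, Swan conductors for $p$-adic differential modules, II: global variation, arXiv:0705.0031.

\bibitem{MSS} U. Meierfrankenfeld, B. Stellmacher and G. Stroth, Finite groups of local characteristic $p$: an overview, in \emph{Groups, combinatorics and geometry (Durham, 2001)}, World Scientific, 2003, 155--192.

\bibitem{Mori} S. Mori, Projective manifolds with ample tangent bundles, \emph{Ann. of Math.} 110 (1979), 593--606.

\bibitem{PS1} C. Parker and G. Stroth, An identification theorem for the sporadic simple groups $\mathrm F_2$ and $\mathrm M(23)$, \emph{J. Group Theory} 16 (2013), 319--352.

\bibitem{PS2} C. Parker and G. Stroth, Strongly $p$-embedded subgroups, \emph{Pure Appl. Math. Q.} 7 (2011), 797--858.

\bibitem{Pries} R. Pries, Families of wildly ramified covers of curves, \emph{Amer. J. Math.} 124 (2002), 737--768.

\bibitem{Ramero} L. Ramero, Local monodromy in non-Archimedean analytic geometry, \emph{Publ. Math. IH\'ES} 102 (2005), 167--280.

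\bibitem{Ray1} M. Raynaud, Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar, \emph{Invent. Math.} 116 (1994), 425--462.

\bibitem{Ray2} M. Raynaud, Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$, \emph{Ann. Sci. \'Ecole Norm. Sup.} 32 (1999), 87--126.

\bibitem{Serre} J.-P. Serre, \emph{Local fields}, Graduate Texts in Math. 67, Springer, 1979.

\end{thebibliography}

\end{document}
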